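\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\advance\textwidth 24mm  \advance\oddsidemargin -12mm
\advance\textheight 25mm \advance\topmargin -15mm

\newcommand{\ee}{{\bf e}}
\newcommand{\nn}{{\bf n}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Conformal types of isothermic tori and of Bonnet pairs}
\author{Claude}
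\date{Autonomous unpublished manuscript}
\maketitle

{\small {\bf Abstract.} We prove that the conformal types of smooth
isothermic tori in $\bbR^3$ form a dense subset of Hausdorff dimension
one of the moduli space. In particular, almost every Riemann surface of
genus one has no isothermic immersion. It follows that the global Bonnet
problem has no solution in almost every conformal class of tori: in such
a class every immersed torus is determined by its metric and its mean
curvature. It follows also that Sard's theorem holds for the map which
assigns to an immersed torus its conformal type. No analyticity or finite
type assumption is made. The proof rests on a dichotomy for the spectral
curve of an isothermic torus: either all curvature lines are closed, or
the handles of the curve form a lacunary sequence.}

\section{Introduction}\label{Sect: intro}

The subject of this paper is a global question about isothermic
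surfaces: which closed Riemann surfaces do they realize? We answer it, up
to the size of the exceptional set, in genus one.

Isothermic surfaces are the orthogonal Koenigs nets. Their local theory
is governed by the dual net and by the Moutard representative in the
light cone, and Bobenko and Suris \cite{BS} showed that the same two
objects govern the discrete isothermic nets of \cite{BP}. Much less is
understood about closed isothermic surfaces, although they are the
exceptional objects in two basic problems of surface theory.

The first is the problem of Bonnet: do the metric and the mean curvature
determine a surface? Two non-congruent immersions with the same metric
and the same mean curvature are called a {\em Bonnet pair}, and such
pairs correspond to isothermic surfaces \cite{Bi, KPP}. Lawson and
Tribuzy \cite{LT} proved that there are no Bonnet pairs of spheres, and
asked about higher genus. Bobenko, Hoffmann and Sageman-Furnas
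\cite{BHS1}, guided by a discrete isothermic torus, constructed Bonnet
pairs of tori. Uniqueness theorems for tori, such as those of
\cite{RH, JMN}, make geometric assumptions on the surface.

The second is the description of the space of conformal immersions. Every
closed Riemann surface embeds conformally into $\bbR^3$ \cite{Ga}. The
map which sends an immersion to its point in Teichm\"uller space is a
submersion except at the isothermic immersions \cite{BPP, Ri}. This
degeneracy is a standing difficulty in variational problems with
prescribed conformal type \cite{KS, Ri}.

In both problems one would like to know whether a generic conformal type
avoids the exception altogether. To our knowledge, no restriction on the
conformal type of an isothermic torus has been known. Dimension counts
are available for classes of finite spectral genus, such as tori of
constant mean curvature, see \cite{KSS, HOS}. But isothermic tori come in
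families depending on arbitrary functions \cite{BHS2}, and Sard's theorem
is false in infinite dimension. It fails for cubic polynomials on a
Hilbert space \cite{Ku}, and it was recently found to fail for
sub-Riemannian endpoint maps \cite{LRT2}.

The main results of the paper are the following.
\begin{itemize}
\item The set of conformal types of smooth isothermic tori in $\bbR^3$
 has Hausdorff dimension one (Theorem \ref{Th: main}). If one family of
 curvature lines is closed, the rotation number of the other one lies in
 a fixed set of Hausdorff dimension zero.
\item Outside this set of conformal types, every immersed torus is
 determined by its metric and its mean curvature (Corollary
 \ref{Cor: Bonnet}), and is a regular point of the Teichm\"uller map
 (Corollary \ref{Cor: Sard}).
\item An isothermic torus either has only closed curvature lines, or the
 handles of its spectral curve obey a resonance law (Theorem
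 \ref{Th: dichotomy}). This law leaves room for only $O(\log N)$ handles
 up to frequency $N$ (Lemma \ref{Lem: patterns}).
\end{itemize}
We do not know whether the first two statements hold in higher genus or
in higher codimension.

Several tools are borrowed. Defining a spectral curve by the holonomy of
a family of flat connections goes back to Hitchin \cite{Hi}. Spectral
curves of infinite genus with small handles are studied in
\cite{FKT, BPeP}, and the use of a quasimomentum as a coordinate comes
from \cite{MO}. The one-form in Sect.~\ref{Subsect: contact} is the basic
object of Whitham theory \cite{Kr, GS}. The last step follows Yomdin's
method of near-critical values \cite{Yo}, with a curve argument in the
manner of D'Acunto and Kurdyka \cite{DK}. Yomdin's method was used in
infinite dimension by Lerario, Rizzi and Tiberio \cite{LRT1}, for sets
with exponentially decaying Kolmogorov widths. Spaces of smooth
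immersions are far too large for this. The lacunarity of the handles is
what makes the method applicable here.

\section{Isothermic tori and Bonnet pairs}\label{Sect: tori}

\subsection{Definitions and main theorem}\label{Subsect: main}

All immersions are of class $C^\infty$. We identify $(x,y)\in\bbR^2$ with
$x+iy\in\bbC$, and $\Gamma\subset\bbR^2$ is a lattice.

\begin{dfn}[Isothermic torus]\label{Def: iso}
An immersion $f:\bbR^2/\Gamma\to\bbR^3$ is an {\em isothermic torus}, if
\[
|f_x|=|f_y|=:s,\qquad \langle f_x,f_y\rangle=0,\qquad
f_{xy}\in{\rm span}(f_x,f_y).
\]
\end{dfn}
Umbilic points are allowed. Up to a rotation of the coordinates, the
definition says that the Hopf differential is a real multiple of a
non-zero holomorphic quadratic differential. This is the usual global
notion \cite{KPP, BPP, Ri}.

For a positively oriented basis $\gamma_j=x_j+iy_j$ $(j=1,2)$ of
$\Gamma$, put
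\[
\tau=\gamma_2/\gamma_1,\qquad \theta_1=x_2/x_1,\qquad \theta_2=y_2/y_1.
\]
The point $\tau$ of the upper half-plane is the {\em conformal type}. The
numbers $\theta_1\neq\theta_2$ in $\bbR\cup\{\infty\}$ are the {\em
rotation numbers} of the curvature lines $x={\rm const}$ and
$y={\rm const}$. A family of curvature lines is closed exactly when its
rotation number is rational or infinite. Let $\cI$ be the set of all
$\tau$ arising from all isothermic tori and all bases.

\begin{thm}[Conformal types of isothermic tori]\label{Th: main}\quad

1) The set $\cI$ is dense in the upper half-plane and has Hausdorff
dimension one. It is meagre and has measure zero.

2) For each fixed value of one rotation number, the values taken by the
other one on isothermic tori form a set of Hausdorff dimension zero.
\end{thm}

The lower bound is immediate. Stereographic images of products of two
circles in $S^3$ realize all $\tau\in i\bbR_+$. Passing to sublattices
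shows that $\cI$ is invariant under ${\rm GL}_2^+(\bbQ)$. Hence $\cI$
contains every hyperbolic geodesic with rational endpoints. The upper
bounds are proved in Sects.~\ref{Sect: curve}--\ref{Sect: cover}.

An immersion of a closed surface is a critical point of the map to
Teichm\"uller space, if and only if its Hopf differential is a real
multiple of a non-zero holomorphic quadratic differential (\cite{BPP},
\cite[Lemma V.1]{Ri}). This gives at once:

\begin{cor}[Sard's theorem for immersed tori]\label{Cor: Sard}
The critical values of the map from smooth immersions of the torus into
$\bbR^3$ to Teichm\"uller space form a set of Hausdorff dimension one.
\end{cor}

\subsection{Bonnet pairs}

\begin{cor}[Generic uniqueness in the Bonnet problem]\label{Cor: Bonnet}
Let two immersions of a torus into $\bbR^3$ have the same metric and the
same mean curvature function. If the conformal type of the metric is not
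in $\cI$, they are congruent.
\end{cor}
{\bf Proof.} This is a global form of Bianchi's correspondence
\cite{Bi, KPP}. Let $f^\pm:\bbR^2/\Gamma\to\bbR^3$ be non-congruent, with
the metric $s^2(dx^2+dy^2)$ and equal mean curvatures. By the Codazzi
equation, the difference of their Hopf differentials is holomorphic,
hence a non-zero constant. After a rotation of the coordinates, the
second fundamental forms differ by $2c\,dx\,dy$ with a constant $c\neq0$.

Consider the frames $F^\pm=(f^\pm_x/s,f^\pm_y/s,\nn^\pm)$ and the map
$G=F^+(F^-)^{-1}$ from $\bbR^2/\Gamma$ to ${\rm SO}(3)$. Identify
${\rm so}(3)$ with $\bbR^3$ by the cross product. The frame equations
give
\[
\beta:=G^{-1}dG=c\,s^{-2}\,(f^-_x\,dx-f^-_y\,dy).
\]
So $G$ is a conformal immersion into ${\rm SO}(3)$ with its round metric,
and its normal in the left trivialization is $\nn^-$. The mixed
coefficient of its second fundamental form is
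\[
\tfrac12\big\langle\partial_y\beta(\partial_x)+
\partial_x\beta(\partial_y),\nn^-\big\rangle
=\tfrac12\,c\,s^{-2}\langle f^-_{xy}-f^-_{xy},\nn^-\rangle=0.
\]
The map $G$ lifts to an immersion $\bbR^2/2\Gamma\to S^3$. A
stereographic projection of this lift is an isothermic torus, and
$2\Gamma$ is similar to $\Gamma$. $\Box$

\subsection{Adapted bases and the Moutard representative}

Call a basis {\em adapted}, if $\sigma:=y_1/x_1\in[\frac12,2]$ and
$|\theta_1|,|\theta_2|<1$. Such a basis exists. Indeed, take a long
primitive vector $\gamma_1$ with $\sigma\in[\frac12,2]$, and choose
$\gamma_2$ so that $|\Re\tau|\le\frac12$. Then
$\theta_j=\Re\tau+O(|\gamma_1|^{-2})$. A change of basis acts on
$\tau,\theta_1,\theta_2$ by one of countably many fractional linear maps.
So we may, and do, use adapted bases only. For $\tau=\tau_1+i\tau_2$ we
have
\begin{equation}\label{eq: tau}
\tau_1=\frac{\theta_1+\sigma^2\theta_2}{1+\sigma^2},\qquad
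\tau_2=\frac{\sigma(\theta_2-\theta_1)}{1+\sigma^2},\qquad
\theta_1=\tau_1-\sigma\tau_2,\qquad \theta_2=\tau_1+\tau_2/\sigma .
\end{equation}

Let $\ee_0,\ee_\infty\in\bbR^{4,1}$ be isotropic vectors orthogonal to
$\bbR^3$, with $\langle\ee_0,\ee_\infty\rangle=-\frac12$. By a theorem of
Darboux, see \cite[Sect.~2.2]{BS}, the representative
$Y=s^{-1}(f+\ee_0+|f|^2\ee_\infty)$ of an isothermic torus satisfies
\begin{equation}\label{eq: Moutard}
\langle Y,Y\rangle=0,\qquad \langle dY,dY\rangle=dx^2+dy^2,\qquad
Y_{xy}\in\bbR\, Y .
\end{equation}
Write $(u\wedge v)w=\langle u,w\rangle v-\langle v,w\rangle u$, and put
\[
\eta=Y\wedge(Y_x\,dx-Y_y\,dy).
\]
This is the product of the Koenigs net $sY$ with the differential of its
dual. By (\ref{eq: Moutard}) the form $\eta$ is closed and its two
coefficients commute. Hence the well-known system (see \cite{HJ})
\begin{equation}\label{eq: Lax}
d\Psi=\tfrac{\lambda}{2}\,\eta\,\Psi,\qquad \Psi:\bbR^2\to\bbC^5,
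\end{equation}
is compatible for every $\lambda\in\bbC$.

\section{Spectral curve of an isothermic torus}\label{Sect: curve}

\subsection{Multipliers}

The monodromy matrices of (\ref{eq: Lax}) along $\gamma_1,\gamma_2$ are
commuting elements of ${\rm SO}(5,\bbC)$, entire in $\lambda$. Write
their joint eigenvalues as $(e^{\pi ip},e^{\pi iq})$, where
$(p,q)\in\bbT:=(\bbC/2\bbZ)^2$. These five {\em multipliers}, counted
with multiplicity, form a multiset $\Lambda(\lambda)$ which depends
continuously on $\lambda$. It is symmetric, $\Lambda=-\Lambda$, and has
sum zero. Both matrices are $I+O(\lambda)$, so
\begin{equation}\label{eq: at zero}
(p,q)=O(\lambda)\qquad{\rm as}\quad\lambda\to0 .
\end{equation}
Put $\lambda=k^2$, $\ a(k)=k(x_1,x_2)/(\pi i)$ and $b(k)=k(y_1,y_2)/\pi$.

When a formal series occurs in an estimate with an error of order $M$, we
mean a sufficiently long partial sum, and the estimate is claimed for
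every $M$.

\begin{lem}[Asymptotics of multipliers]\label{Lem: asympt}
There are five formal series in $1/k$, of the form $\pm a(k)+O(1/k)$,
$\pm b(k)+O(1/k)$ and $O(1/k)$, such that every point of $\Lambda(k^2)$
lies within $O(|k|^{-M})$ of one of them. For large $k$ on a suitable ray
off the coordinate axes, exactly one multiplier lies near each of the
five points $\pm a,\pm b,0$, and the monodromy along $\gamma_1$ has simple
eigenvalues.
\end{lem}
{\bf Proof.} Complete $Y,Y_x,Y_y$ to a periodic frame. Take the unit
vector $\hat\nn=\nn+2\langle f,\nn\rangle\ee_\infty$, which is orthogonal
to all three. Take the isotropic vector $Z$ orthogonal to
$Y_x,Y_y,\hat\nn$ with $\langle Y,Z\rangle=1$. Write
\[
\Psi=\tfrac k2(\psi_2-\psi_1)Y+\psi_3Y_x+\psi_4Y_y
+\tfrac1k(\psi_1+\psi_2)Z+\psi_5\hat\nn .
\]
By (\ref{eq: Moutard}), the system (\ref{eq: Lax}) becomes
$d\psi=(kA+B_0+k^{-1}B_1)\psi$ with smooth periodic $B_0,B_1$. The
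leading part reads
\[
d\psi_1=k\psi_3\,dx,\quad d\psi_3=k\psi_1\,dx,\quad
d\psi_2=k\psi_4\,dy,\quad d\psi_4=-k\psi_2\,dy,\quad d\psi_5=0,
\]
and $B_0$ only couples $\psi_5$ with $\psi_3,\psi_4$. After a constant
change of basis,
\[
A={\rm diag}(dx,-dx,i\,dy,-i\,dy,0),
\]
and the diagonal of $B_0$ vanishes.

We diagonalize formally, as in \cite{DS}. The entries of $A(\gamma_1)$
are distinct. So there is a formal gauge transformation
$I+k^{-1}G_1+\ldots$ with smooth periodic coefficients, found by an
algebraic recursion, after which the coefficient form $\Omega$ has
$\Omega(\gamma_1)$ diagonal. By compatibility, the off-diagonal part $X$
of $\Omega(\gamma_2)$ satisfies
$\partial_{\gamma_1}X=[\Omega(\gamma_1),X]$. Its leading coefficient
therefore commutes with $A(\gamma_1)$, whence $X=0$. Now
$\Omega=kA+O(1/k)$ is diagonal with closed periodic entries. A diagonal
formal gauge transformation removes their exact parts. We obtain five
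formal one-forms $\alpha_l(k)$ with constant coefficients.

Truncating the gauge transformation, we get for large $k$ an equivalent
periodic system $d\varphi=({\rm diag}(\alpha_l)+O(k^{-M}))\varphi$. A
multiplier $(p,q)$ gives a solution $\varphi=e^\ell\varphi_0\neq0$, where
$\varphi_0$ is periodic and $\ell$ is linear with $\ell(\gamma_1)=\pi ip$,
$\ell(\gamma_2)=\pi iq$. Then
\[
\big\|d\varphi_0+(d\ell-{\rm diag}(\alpha_l))\varphi_0\big\|_{L^2}
\le C|k|^{-M}\|\varphi_0\|_{L^2}.
\]
By Parseval's identity, $|d\ell+i\xi-\alpha_l|\le C|k|^{-M}$ for some $l$
and some constant form $\xi$ with periods in $2\pi\bbZ$. Evaluating on
$\gamma_1,\gamma_2$ gives the first claim.

Choose a ray on which the real parts of $\pm kx_1,\pm iky_1,0$ are
distinct. Along $\gamma_1$ the system is the periodic ordinary
differential equation $\psi'=(kA(\gamma_1)+O(1))\psi$. Scale the term
$O(1)$ continuously to zero. By the same Parseval estimate, the real
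parts of the Floquet exponents stay within $O(1)$ of those five numbers.
So there is exactly one exponent near each of them. $\Box$
\smallskip

Outside a discrete set of $\lambda$, the multipliers are thus five
distinct locally holomorphic functions. Near the ray of Lemma
\ref{Lem: asympt}, the multiplier close to $0$ is its own negative, hence
equal to $0$. So one of the five functions vanishes identically. The
other four define a four-sheeted branched covering
$\lambda:\Sigma\to\bbC$ and a holomorphic map $(p,q):\Sigma\to\bbT$. We
call the Riemann surface $\Sigma$ the {\em spectral curve}.

\subsection{Ends and handles}\label{Subsect: ends}

For large $k$, the distance in $\bbT$ between $\pm a(k)$ and $\pm b(k)$
is at least ${\rm const}\cdot|k|$. Indeed, $\Im a$ is a multiple of
$(x_1,x_2)$ of size comparable to $|\Re k|$, and $\Im b$ is a multiple of
$(y_1,y_2)$ of size comparable to $|\Im k|$. We treat the two pairs
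alike. Put $\zeta=kx_1/(\pi i)$ for $j=1$ and $\zeta=ky_1/\pi$ for $j=2$.
Then $a$, respectively $b$, equals $\zeta(1,\theta_j)$, and
\begin{equation}\label{eq: A}
\lambda=A_j\zeta^2,\qquad A_1=-\pi^2/x_1^2,\qquad A_2=\pi^2/y_1^2,
\qquad \sigma^2=-A_1/A_2 .
\end{equation}
We often drop the index $j$.

\begin{lem}[Handles]\label{Lem: handles}
For large $R$ and for $j=1,2$ the following holds.

1) On $U=\{|\zeta|>R,\ \dist(\zeta,\bbZ)>\frac1{10}\}$ exactly one
multiplier is close to $\zeta(1,\theta)$. It lifts to a holomorphic map
$(p,q):U\to\bbC^2$ with asymptotic expansions
$P(\zeta)=\zeta+O(1/\zeta)$ and $Q(\zeta)=\theta\zeta+O(1/\zeta)$.

2) For all large $\zeta$, two sheets of $\Sigma$ carry the multipliers
$\pm\zeta(1,\theta)+o(1)$.

3) For every integer $n$ with $|n|$ large there are numbers $t_n,q_n$, a
holomorphic coordinate $v$ and a holomorphic function $g$ on the disc
$|\zeta-n|\le\frac15$, such that on the intersection of this disc with
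$U$
\begin{equation}\label{eq: handle}
(p-n)^2=v^2+t_n,\qquad q=q_n+(p-n)g .
\end{equation}
If $t_n\neq0$, then $q_n\in\bbZ$. On the whole disc,
\begin{equation}\label{eq: handle est}
t_n=O(n^{-M}),\qquad n+v=P(\zeta)+O(n^{-M}),\qquad
q_n+vg=Q(\zeta)+O(n^{-M}).
\end{equation}
\end{lem}
{\bf Proof.} On $U$ the point $\zeta(1,\theta)$ stays at distance at
least $\frac1{10}$ from the other four of the points $\pm a,\pm b,0$. So
the number of multipliers near it is locally constant. We may take $U$
connected, and then this number is one by Lemma \ref{Lem: asympt}. This
proves 1), and 2) on $U$.

On the disc $|\zeta-n|\le\frac14$, the variable $\zeta$ belonging to the
other value of $j$ has a large imaginary part. So 1) accounts for two of
the four sheets. The remaining two multipliers have sum zero; call them
$\pm(p,q)$. Even holomorphic functions of $(p,q)$ are holomorphic in
$\zeta$, because they are continuous and are holomorphic off a discrete
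set. Apply the maximum principle to $\cos\pi p$, $\cos\pi q$ and
$\cos\pi(p+q)$, which separate the points of $\bbT/\pm$. It shows that
$\pm(p,q)=\pm\zeta(1,\theta)+o(1)$ on the whole disc. This proves 2).

Let $m$ be an integer nearest to $\theta n$. Since $|\theta|<1$, both
multipliers lie in the open polydisc of radius one about $(n,m)$. This
polydisc embeds into $\bbT$, and the involution $-1$ acts on it as the
reflection in the centre. Therefore
\[
(p-n)^2,\qquad (p-n)(q-m),\qquad (q-m)^2
\]
are holomorphic functions on the disc. By the maximum principle,
$(p-n)^2=(P-n)^2+O(n^{-M})$ there. On a slightly smaller disc this
function has a single critical point, which is non-degenerate. Let $t_n$
be the critical value. Then $(p-n)^2=v^2+t_n$, with $t_n$ and $v$ as in
(\ref{eq: handle est}).

If $t_n\neq0$, the function $(p-n)(q-m)$ vanishes at the two simple zeros
of $(p-n)^2$, since its square does. We put $q_n=m$ and
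$g=(p-n)(q-m)/(p-n)^2$. If $t_n=0$, then $p-n=v$. The function $q-m$ is
then meromorphic with a holomorphic square, hence holomorphic, and we
write $q=q_n+vg$. In both cases $q_n+vg=q+O(t_n)$ on the circle
$|\zeta-n|=\frac15$. The maximum principle gives the last estimate in
(\ref{eq: handle est}). $\Box$
\smallskip

We say that the handle $n$ is {\em open}, if $t_n\neq0$.

Next we compactify. Choose a large circle $|\lambda|=\rho$ whose radii
$|\zeta|=R_j$ satisfy $\dist(R_j,\bbZ)>\frac15$ for both $j$. This is
possible, since each condition holds on a set of values of $|k|$ of
density $\frac35$. The part $\Sigma_0$ of $\Sigma$ over
$|\lambda|\le\rho$ is bounded by the two circles $|\zeta|=R_j$. Attach
the two discs $\{|\zeta|\ge R_j\}\cup\{\infty_j\}$ to it. We get a compact
Riemann surface $S$, on which $\lambda$ is meromorphic with the divisor
$D-2\infty_1-2\infty_2$, where $\deg D=4$.

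Fix once and for all a smooth function $\chi:\bbC\to[0,1]$ with $\chi=1$
for $|w|\le\frac1{20}$ and $\chi=0$ for $|w|\ge\frac18$. Fix also a small
absolute constant $t_0>0$. For large $\rho$ we have $|t_n|<t_0$ whenever
$|n|>R_j$. The formula
\[
v=w\big(1-t_n(1-\chi(w))/w^2\big)^{1/2}
\]
then defines a smooth coordinate $w$ on a disc
$\Delta_n=\{|w|<\frac16\}\subset S$. It is $O(t_n)$-close to $v$ in $C^1$.
The function
\begin{equation}\label{eq: h}
h_n:=w^2+t_n\chi(w)=v^2+t_n
\end{equation}
is holomorphic on $\Delta_n$, and $w=p-n$ near $\partial\Delta_n$. Define
\[
\hat p=n+w,\qquad \hat q=q_n+wg\qquad{\rm on}\ \Delta_n,
\]
and $\hat p=p$, $\hat q=q$ outside these discs. These are smooth maps
$S\setminus\{\infty_1,\infty_2\}\to\bbC/2\bbZ$, with distinguished lifts
to $\bbC$ on the two ends. By (\ref{eq: handle est}) and Cauchy's
estimates, on the ends
\begin{equation}\label{eq: hat asympt}
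\hat p=P(\zeta)+O(\zeta^{-M}),\qquad \hat q=Q(\zeta)+O(\zeta^{-M}),
\end{equation}
together with first derivatives.

\subsection{A dichotomy}

\begin{thm}[Closed curvature lines or resonance law]\label{Th: dichotomy}
\quad

1) If $S$ is disconnected, then $\theta_1$ and $\theta_2$ are rational.

2) If $S$ is connected, then for $j=1,2$ there are an integer $r_j\ge1$
and a number $\kappa_j\neq0$ such that on the $j$-th end
\begin{equation}\label{eq: resonance}
n^{r_j}(q_n-\theta_jn)=\kappa_j+O(1/n).
\end{equation}
\end{thm}
{\bf Proof.} 1) In this case $\Sigma$ has a component $\Sigma^j$ which is
a double covering of $\bbC$ and carries the multipliers
$\pm\zeta(1,\theta_j)+o(1)$. The function $\Im(q-\theta_jp)$ is
single-valued and harmonic on $\Sigma^j$, and tends to zero at infinity.
So it vanishes, and $dq=\theta_j\,dp$.

Suppose that $\theta_j$ is irrational. The periods of $dp$ and $dq$ are
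even integers, so they all vanish, and $p,q$ lift to functions on
$\Sigma^j$. Let $p^\pm(\lambda)$ be the values of $p$ on the two sheets.
The function $(p^+-p^-)^2$ is entire, and equals $4\zeta^2+O(1)$ on $U$.
Hence it is a polynomial in $\lambda$ of degree exactly one. On the other
hand, $p^\pm(0)$ and $q^\pm(0)$ are even integers, and $q-\theta_jp$ is
constant. Thus $p^+(0)=p^-(0)$, and (\ref{eq: at zero}) gives
$(p^+-p^-)^2=O(\lambda^2)$. This is a contradiction.

2) Evaluating (\ref{eq: hat asympt}) at the centre of $\Delta_n$, we see
that (\ref{eq: resonance}) holds as soon as the formal series
$Q-\theta P$ is not zero. Suppose that it is zero on one end. Then
$u=\hat q-\theta\hat p$ is $O(\zeta^{-M})$ there for every $M$. We claim
that $u=0$ on a half-plane.

The function $u$ is holomorphic outside the discs $\Delta_n$. On
$\Delta_n$ we have $u=u|_{w=0}+w(g-\theta)$. The maximum principle gives
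$|g-\theta|\le12\sup_{\Delta_n}|u|$, and therefore
\[
|\db u|\le C|t_n|\sup_{\Delta_n}|u|\qquad{\rm on}\ \Delta_n .
\]
For a large integer $M$ consider the bounded function $F=\zeta^Mu$ on
$|\zeta|\ge M+\frac12$, and let $\|F\|$ be its supremum there. On each
disc $\Delta_n$ in this region, $|\zeta|^M$ varies by a factor bounded
independently of $M$. So $|\db F|\le C|t_n|\,\|F\|$ on $\Delta_n$. The
Cauchy transform of $\db F$ is thus bounded by
$C\sum_{|n|>M}|t_n|\,\|F\|\le\frac14\|F\|$. The difference between $F$
and this transform is bounded and holomorphic. By the maximum principle,
\[
\|F\|\le\max_{|\zeta|=M+1/2}|F|+\tfrac12\|F\|,\qquad{\rm hence}\qquad
|u(\zeta)|\le C\Big(\frac{M+1/2}{|\zeta|}\Big)^M .
\]
Taking $M=\lfloor|\zeta|/2\rfloor$, we find $|u|\le Ce^{-c|\zeta|}$ with
$c>0$. A holomorphic function on a closed half-plane which decays
exponentially vanishes identically, by the Phragm\'en--Lindel\"of
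principle. So $u=0$ for large $\Im\zeta$.

The complement of the discs $\Delta_n$ in $S\setminus\{\infty_1,
\infty_2\}$ is connected. Hence $dq=\theta\,dp$ on the other end as well.
This contradicts $\theta_1\neq\theta_2$. $\Box$

\section{Deformations of spectral curves}\label{Sect: deform}

In this section we place all connected spectral curves into countably
many holomorphic families. Most members of these families do not come
from tori.

\subsection{Notion of a base}

\begin{dfn}[Base]\label{Def: base}
A {\em base} consists of the following data.
\begin{itemize}
\item A compact connected Riemann surface $S_0$, two points
 $\infty_1,\infty_2\in S_0$, and a holomorphic map
 $p_0:S_0\setminus\{\infty_1,\infty_2\}\to\bbC/2\bbZ$ with all critical
 values in $\bbQ(i)$.
\item Two disjoint punctured neighbourhoods of $\infty_1,\infty_2$, the
 {\em ends}. On each of them a lift of $p_0$ is fixed, which maps it
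 biholomorphically onto $\{|p_0|>R_j'\}$, with a rational $R'_j\ge2$.
\item An effective divisor $D$ of degree four outside the ends, with
 $p_0=0$ on its support.
\item A rational number $\varrho>0$ such that the zeros $o_i$ of $dp_0$
 outside $D$ have disjoint conical neighbourhoods
 $\Delta'_i=\{|p_0-p_0(o_i)|<\varrho\}$, whose closures avoid $D$ and the
 ends.
\end{itemize}
\end{dfn}
There are only countably many bases up to isomorphism. Indeed, for a
suitable integer $M$, the flat surface $(S_0,dp_0)$ is tiled by squares
of side $1/M$, with vertices at the zeros of $dp_0$ and at the points of
$D$. Apart from two complements of large squares in $\bbC$, it is glued
from finitely many tiles.

Let $\Delta_n$ denote those discs $\{|w|<\frac16\}$, $w=p_0-n$,
$n\in\bbZ$, which lie in the ends. The index $n$ will run over the discs
of both ends. We consider parameters
\[
z=(z_i),\quad |z_i|<t_0\varrho,\qquad\qquad t=(t_n),\quad |t_n|<t_0,\quad
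\|t\|:=\sum_n|n|^3|t_n|<\infty .
\]
They form an open set in a separable Banach space. Put
\begin{equation}\label{eq: p deformed}
p=p_0+z_i\,\chi\Big(\frac{p_0-p_0(o_i)}{6\varrho}\Big)\quad{\rm on}\
\Delta'_i,\qquad p=p_0\quad{\rm elsewhere},
\end{equation}
and $h_n=w^2+t_n\chi(w)$ on $\Delta_n$. Let $\mu$ be the Beltrami
differential equal to $\db p/\partial p$ on $\Delta'_i$, to
$\db h_n/\partial h_n$ on $\Delta_n$, and to zero elsewhere. It is
supported in the annuli where $\chi$ is not constant, and depends
holomorphically on $(z,t)$. For small $t_0$ we have $|\mu|\le\frac12$,
and $|\mu|\le C|t_n|$ on $\Delta_n$. So $\mu$ is continuous on $S_0$, and
smooth away from $\infty_1,\infty_2$. Put $\db_\mu=\db-\mu\partial$.

Consider the line bundles
\[
\cL={\mathcal O}(2\infty_1+2\infty_2-D),\qquad
\cL'={\mathcal O}(\infty_1+\infty_2-D).
\]
We regard their sections as functions with the indicated poles and zeros.
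Our unknowns are $\lambda\in W^{1,4}(\cL)$ and a map
$q:S_0\setminus\{\infty_1,\infty_2\}\to\bbC/2\bbZ$. The map $q$ is
required to lift locally to $W^{1,4}$-sections of $\cL'$, and its lifts
on the two ends are part of the data. The difference of two such maps
comes from a global section of $\cL'$, unless there is an obstruction in
the countable group $H^1(S_0,{\rm supp}\,D\cup\{\infty_1,\infty_2\};
\bbZ)$. So these maps form countably many affine spaces over
$W^{1,4}(\cL')$.

Let $q_n$ be the value of $q$ at the centre of $\Delta_n$, and put
$g=(q-q_n)/w$ on $\Delta_n$. Our equations are
\begin{equation}\label{eq: Beltrami}
E\lambda:=\db_\mu\lambda=0,\qquad
E'q:=\left\{\begin{array}{ll}
w\,\db_\mu g=\db_\mu q+\mu\,(q-q_n)\,dw/w & {\rm on}\ \Delta_n,\\
\db_\mu q & {\rm elsewhere}\end{array}\right\}=0 .
\end{equation}
Both $E$ and the linear part of $E'$ are Fredholm operators from
$W^{1,4}$ to $L^4$, depending holomorphically on $(z,t)$. Indeed, their
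principal part is a Beltrami operator with a continuous coefficient. In
the coordinate $1/p_0$ and in holomorphic trivializations at $\infty_j$,
the remaining terms are bounded on $\Delta_n$ by $C|n|^2|t_n|$ times the
supremum norm of the section. They are therefore compact.

To any pair $(\lambda,q)$ we assign the numbers
\[
A_j=(\lambda/p_0^2)(\infty_j),\qquad \theta_j=(q/p_0)(\infty_j).
\]
Since $W^{1,4}\subset C^0$, the functionals $A_j$, $\theta_j$ and $q_n/n$
are Lipschitz, uniformly in $n$.

\begin{lem}[Spectral curves as solutions]\label{Lem: solutions}
Every isothermic torus with connected $S$ gives a base, parameters
$(z,t)$ and a solution $(\lambda,q)$ of (\ref{eq: Beltrami}). The numbers
$t_n,q_n,A_j,\theta_j$ are those of Sect.~\ref{Sect: curve}, and
$\lambda$ is a nowhere vanishing section of $\cL$.
\end{lem}
{\bf Proof.} By (\ref{eq: hat asympt}), for large $\rho$ the map $\hat p$
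is an orientation preserving diffeomorphism from each end of $S$ onto a
neighbourhood of infinity. On $\Sigma_0$ it is holomorphic. Let $o_i$ be
its finitely many critical points outside $D$. Choose a small rational
$\varrho$, and numbers $a_i\in\bbQ(i)$ such that $z_i=\hat p(o_i)-a_i$
satisfy $|z_i|<t_0\varrho$. The map
\[
u\mapsto u+z_i\chi\big((u-a_i)/(6\varrho)\big)
\]
is a diffeomorphism of the disc $|u-a_i|<\varrho$. It is the identity
near the boundary and a translation near the centre. Let $p_0$ be the
composition of $\hat p$ with the inverse of this map on the corresponding
neighbourhood of $o_i$, and let $p_0=\hat p$ elsewhere. Give $S$ the
complex structure in which $p_0$ is holomorphic, with the coordinate
$1/p_0$ at $\infty_j$. Take rational numbers
$R'_j\in(R_j+\frac1{100},R_j+\frac1{50})$. This is a base.

By (\ref{eq: h}) and (\ref{eq: p deformed}), $\mu$ is the Beltrami
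differential of the original complex structure of $S$. So $\lambda$ and
$\hat q$ satisfy (\ref{eq: Beltrami}). Near $D$ both are holomorphic, and
$\hat q=O(\lambda)$ by (\ref{eq: at zero}). By (\ref{eq: hat asympt}),
$\lambda/p_0^2$ and $\hat q/p_0$ are Lipschitz functions of $1/p_0$ near
$\infty_j$, with the values $A_j$ and $\theta_j$ there. $\Box$

\subsection{Charts}

Fix a base. Fix also a small disc $O\subset S_0$ which avoids $D$, the
ends and all $\Delta'_i$.

\begin{lem}[Charts]\label{Lem: charts}
Consider a solution given by Lemma \ref{Lem: solutions}. There are a ball
$B$ of parameters $b=(z,z',t)$, where $z'$ ranges over a
finite-dimensional space, holomorphic maps $\lambda(b)$, $q(b)$,
$c(b)=(c_1,\ldots,c_l)$ on $B$, and pairs $\phi_1,\ldots,\phi_l$ of
smooth $(0,1)$-forms supported in $O$, with the following properties.

1) $(E\lambda(b),E'q(b))=\sum_ic_i(b)\phi_i$ for all $b\in B$.

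2) Every solution of (\ref{eq: Beltrami}) close enough to the given one
is of the form $(\lambda(b),q(b))$, with $c(b)=0$ and with $b$ in the
concentric ball of half the radius.

3) On $B$ the maps $\lambda,q,c$ and their derivatives are bounded, and
$\lambda$ is bounded away from zero as a section of $\cL$. The function
$\sigma=\sqrt{-A_1/A_2}$ has a holomorphic branch which stays close to
its given positive value.
\end{lem}
{\bf Proof.} Let a functional on $L^4$ annihilate the range of $E$, or of
the linear part of $E'$, and all smooth forms supported in $O$. It is
represented by a section of class $L^{4/3}$ which vanishes on $O$. Away
from $\infty_1,\infty_2$ and the centres of the $\Delta_n$, this section
solves a homogeneous first order elliptic equation of Cauchy--Riemann
type with smooth coefficients. By Carleman's unique continuation theorem
it is zero. Hence forms supported in $O$ span complements of both ranges.

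Let $z'$ be linear coordinates on the kernels. The implicit function
theorem solves 1) for $c$ and for the components of $(\lambda,q)$
transversal to the kernels. Its uniqueness part gives 2), and 3) is
obtained by shrinking $B$. $\Box$
\smallskip

We call $B$ a {\em chart}, and we say that the tori described in 2) {\em
belong} to it. All spaces involved are separable, and there are countably
many bases. By Lindel\"of's theorem, there are countably many charts such
that every isothermic torus with connected $S$ belongs to one of them.

On a chart we define bounded holomorphic functions $\tau_1,\tau_2$ by
(\ref{eq: tau}). By (\ref{eq: A}), at a point which comes from a torus
they are the real and imaginary parts of its conformal type.

\subsection{The contact inequality}\label{Subsect: contact}

\begin{thm}[Contact inequality]\label{Th: contact}
For every chart there is a constant $C$ with the following property. Let
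$J$ be a finite set of indices $n$. Let $b\in B$ and a tangent vector
$\delta b$ satisfy $t_n=\delta t_n=0$ for $n\notin J$. Then
\begin{equation}\label{eq: contact}
\big|\delta\theta_1-\sigma^2\delta\theta_2\big|
=\big|(1-\sigma^2)\delta\tau_1-2\sigma\,\delta\tau_2\big|
\le C\Big(|\delta c|+\sum_{n\in J}|\delta q_n|+|c|\,\|\delta b\|\Big).
\end{equation}
\end{thm}
{\bf Proof.} The equality follows by differentiating the last two
formulas in (\ref{eq: tau}); the terms with $\delta\sigma$ cancel.

On the complement of $\infty_1,\infty_2$ and of the discs $\Delta_n$ with
$n\in J$, consider the single-valued one-form
\[
\omega=\delta p\,dq-\delta q\,dp,\qquad d\omega=\delta(dp\wedge dq).
\]
Outside $O$ the forms $dp,dq,d\lambda$ are of type $(1,0)$ with respect
to $\mu$, and this remains true along the variation. So $\omega/\lambda$
is closed there. It is regular at $D$, because near $D$ we have
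$\delta p=0$ and $\delta q/\lambda$ is holomorphic. On $O$ we have
$\mu=0$ and $\delta p=0$, so that
\[
d(\omega/\lambda)=-\db(\delta q/\lambda)\wedge dp .
\]
By Lemma \ref{Lem: charts} this is bounded by
$C(|\delta c|+|c|\,\|\delta b\|)$.

On $\Delta_n$, $n\in J$, the functions $h_n$, $g$ and $\lambda$ are
holomorphic with respect to $\mu$. Put
$\omega_n=\frac12(\delta h_n\,dg-\delta g\,dh_n)$. By the same argument,
$\omega_n/\lambda$ is closed on $\Delta_n$. Near $\partial\Delta_n$ we
have $h_n=w^2$, $\delta p=0$ and $q=q_n+wg$, whence
$\omega=\omega_n-\delta q_n\,dw$. Therefore
\[
\Big|\oint_{\partial\Delta_n}\frac\omega\lambda\Big|
=|\delta q_n|\,\Big|\oint_{\partial\Delta_n}\frac{dw}\lambda\Big|
\le C|\delta q_n| ,
\]
with $C$ independent of $n$.

Finally, since $J$ is finite, $\mu$ vanishes near $\infty_j$. There
$\lambda$ and $q$ are meromorphic, and
\[
\frac\omega\lambda=-\Big(\frac{\delta\theta_j}{A_j}+O(1/p)\Big)
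\frac{dp}p .
\]
Stokes' theorem bounds $|\delta\theta_1/A_1+\delta\theta_2/A_2|$ by the
right-hand side of (\ref{eq: contact}). It remains to multiply by $A_1$.
$\Box$
\smallskip

{\bf Remark.} For $c=0$ and constant $q_n$, $n\in J$, the theorem says
that $\tau$ can move only in a direction prescribed by $\sigma$. This is
the spectral form of the fact that isothermic tori are critical points of
the Teichm\"uller map. We need it with the error terms, because it will
be applied to approximate solutions.

\section{Covering the set of conformal types}\label{Sect: cover}

\subsection{Patterns of handles}

Fix integers $r_1,r_2,K\ge1$. Consider the tori for which, on both ends
and for all $n$,
\begin{equation}\label{eq: class}
K^{-1}\le|\kappa_j|\le K,\qquad
\big|n^{r_j}(q_n-\theta_jn)-\kappa_j\big|\le K/|n| .
\end{equation}
The {\em pattern} of such a torus up to $N$ is the list, for each end, of
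the integer pairs $(n,q_n)$ with $t_n\neq0$ and $|n|\le N$.

\begin{lem}[Lacunarity]\label{Lem: patterns}
There are constants $K_1,C_1$, depending only on $r_1,r_2,K$, such that:

1) each end has at most $K_1$ open handles with $2^d\le|n|<2^{d+1}$, for
every $d$;

2) at most $N^{C_1}$ patterns up to $N\ge2$ occur.
\end{lem}
{\bf Proof.} Consider one end, and write $r=r_j$. For real $|\theta|\le2$
and for $(2K)^{-1}\le|\kappa|\le2K$ put
\[
\cR(\theta,\kappa)=\big\{(n,m)\in\bbZ^2:\ n\neq0,\
|n^r(m-\theta n)-\kappa|\le3K/|n|\big\}.
\]
We claim that the number of its points with $H\le|n|<2H$ is bounded in
terms of $K$. These points satisfy $|m-\theta n|\le5K/H$, so the claim is
clear for $H<12K^2$. Also, the determinant of any two of them is at most
$20K$ in absolute value.

If two of the points are linearly independent, then every point is
determined by its determinants with these two. So there are at most
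$(40K+1)^2$ points. Otherwise all points are integer multiples
$l(n_0,m_0)$ of one integer vector, with $|l|<2H$, and
\[
l^{r+1}\,n_0^r(m_0-\theta n_0)=\kappa\,\big(1+O(K^2/H)\big).
\]
For two such multiples with $|l|\ge|l'|$ we get
$|l/l'|\le1+O(K^2/H)$, hence $|l|-|l'|=O(K^2)$. This proves the claim,
and with it 1).

Now approximate $(\theta_j,\kappa_j)$ within $N^{-r-2}$ by a point
$(\theta,\kappa)$ of a fixed grid of size polynomial in $N$. By
(\ref{eq: class}), the pattern is a subset of
$\cR(\theta,\kappa)\cap\{|n|\le N\}$. This set has at most
$K_1(1+\log_2N)$ elements, so it has only polynomially many subsets.
$\Box$

\subsection{A lemma on polynomials}

Give the variable $u\in\bbR$ the weight $1$, and the variables
$\xi_1,\ldots,\xi_m\in\bbR$ integer weights $d_i\in[1,L]$.

\begin{lem}[Near-critical values]\label{Lem: poly}
Let $G_1,\ldots,G_h$ be real polynomials in $(u,\xi)$ of weighted degree
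at most $L$. For $\varepsilon>0$ put
$\Phi=|\xi|^2+\varepsilon^{-2}\sum_lG_l^2$. Suppose that on all tangent
vectors at points of $\{\Phi<4\}$
\begin{equation}\label{eq: poly hyp}
|du|\le K_0\Big(\sum_l|dG_l|+\varepsilon\sum_i|d\xi_i|\Big).
\end{equation}
Then the projection of $\{\Phi\le2\}$ to the $u$-axis has measure at most
\[
4K_0(h+m)\,\varepsilon\,{\mathcal B},\qquad
{\mathcal B}=2L\prod_{i=1}^m\frac{2L}{d_i}.
\]
\end{lem}
{\bf Proof.} Choose a regular value $e$ of the map
$\nabla_\xi\Phi:\bbR^{1+m}\to\bbR^m$ with $|e|\le\frac12$. Then
$\cC=\{\nabla_\xi\Phi=e,\ \Phi<4\}$ is a smooth curve. Let $u$ belong to
the projection of $\{\Phi\le2\}$. The function
$\xi\mapsto\Phi(u,\xi)-\langle e,\xi\rangle$ attains its minimum. At the
minimum point $\Phi-\frac12\sqrt\Phi<3$, so $\Phi<4$, and this point lies
on $\cC$. Hence the measure in question is at most $\int_\cC|du|$.

Let $H$ be one of the functions $G_l,\xi_i$. The integral $\int_\cC|dH|$
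equals the integral over $a\in\bbR$ of the number of non-degenerate
solutions of
\[
\nabla_\xi\Phi=e,\qquad H=a
\]
on $\cC$. These are $m+1$ equations of weighted degree at most $2L$.
Substitute $\xi_i=\xi_i^0+\omega_i^{d_i}$ with generic constants
$\xi_i^0$. Each non-degenerate solution gives $\prod d_i$ non-degenerate
complex solutions of a system of ordinary degree at most $2L$. By
B\'ezout's theorem there are at most ${\mathcal B}$ of the former.

On $\cC$ we have $|G_l|<2\varepsilon$ and $|\xi_i|<2$. Thus
$\int_\cC|dG_l|\le4\varepsilon{\mathcal B}$ and
$\int_\cC|d\xi_i|\le4{\mathcal B}$. Now apply (\ref{eq: poly hyp}).
$\Box$

\subsection{Proof of the main theorem}

It remains to prove the upper bounds in Theorem \ref{Th: main}. By
Theorem \ref{Th: dichotomy}, tori with disconnected $S$ have rational
rotation numbers. By (\ref{eq: tau}) their conformal types lie on
countably many geodesics. The other tori fall into countably many
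classes, each with a fixed chart $B$ and with fixed $r_1,r_2,K$ in
(\ref{eq: class}). We fix one class and an integer $\nu\ge6$.

Below, $C$ denotes constants which depend only on $r_1,r_2,K$. It is
essential that they do not depend on $\nu$. Constants $C'$ may depend on
everything except the scale $L$, the pattern and the number $a$
introduced below.
\smallskip

{\em Step 1: scaled variables.} Let a torus of our class be represented
by $b=(z,z',t)$. By (\ref{eq: handle est}) there is $n_0\ge8$ such that
\[
|t_n|\le|n|^{-\nu-6}\qquad{\rm for}\quad |n|>n_0 .
\]
Denote by $\beta=(\beta_i)$ the finitely many variables $z$, $z'$ and
those $t_n$ with $|n|\le n_0$ which are non-zero for this torus. The
other $t_n$ with $|n|\le n_0$ are kept equal to zero. Taking $n_0$ large,
we can choose a rational radius $\epsilon_0$ and a rational centre
$\beta^0$ such that the polydisc
\[
\Pi=\big\{|\beta_i-\beta_i^0|<\epsilon_0,\quad |t_n|<|n|^{-5}\
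{\rm for}\ |n|>n_0\big\}
\]
lies in $B$, and such that $|\beta-\beta^0|\le2^{-\nu-1}\epsilon_0$ for
our torus. There are countably many possible choices. They divide the
class into countably many subclasses, and we fix one of them, $\cT$.

Introduce complex variables with weights:
\begin{align*}
\xi_i&=2^\nu(\beta_i-\beta_i^0)/\epsilon_0 && {\rm of\ weight}\ 1,\\
\xi_n&=2^{\nu d}|n|^5t_n && {\rm of\ weight}\ d,\ {\rm where}\
2^d\le|n|<2^{d+1},\ |n|>n_0 .
\end{align*}
We list them all as $\xi_i$, with weights $d_i$. Then
$\Pi=\{|\xi_i|<2^{\nu d_i}\}$. Every torus in $\cT$ has
$|\xi|^2\le\frac14+4/n_0\le1$.
\smallskip

{\em Step 2: polynomial approximation.} Let $L$ be a large integer, and
put
\[
N=2^L,\qquad \varepsilon=N^{-(\nu-5)}.
\]
Fix a pattern $\{(n,m_n):n\in J\}$ up to $N$ which occurs in $\cT$. We
work on the finite-dimensional slice of $\Pi$ where $t_n=0$ for
$n\notin J$. By Lemma \ref{Lem: patterns}, apart from the $\beta_i$ this
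slice has at most $2K_1$ variables of each weight $d\le L$, and none of
larger weight.

Let $H$ be one of the $O(L)$ holomorphic functions $c_i$,
$\tau_1$, $\tau_2$ and $q_n$ $(n\in J)$. It is bounded by $C'N$ on $\Pi$.
Let $\tilde H$ be its Taylor polynomial at $\xi=0$ of weighted degree at
most $L$. For $|\xi_i|\le4$, Cauchy's inequalities give
\begin{equation}\label{eq: Taylor}
|H-\tilde H|\le C'N\sum_{d\cdot\alpha>L}2^{-(\nu-2)\,d\cdot\alpha}
\le C'N^{-(\nu-4)}\prod_i(1-2^{-d_i})^{-1}\le C'\varepsilon/N .
\end{equation}
The same bound holds for the first derivatives when $|\xi_i|\le2$.

Take a torus in $\cT$ with this pattern, and replace its $t_n$ with
$|n|>N$ by zero. This gives a point of the slice with $|\xi|\le1$, at
distance at most $C'N^{-\nu-2}$ from the original point. At the original
point $c=0$ and $q_n=m_n$ for $n\in J$. Hence at the new point
\begin{equation}\label{eq: approx sol}
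\tilde c,\qquad \tilde q_n-m_n\ \ (n\in J),\qquad
\tilde\tau_1-\Re\tau,\qquad \tilde\tau_2-\Im\tau
\end{equation}
are all at most $C'\varepsilon/N$ in absolute value. Here $\tau$ is the
conformal type of the torus.
\smallskip

{\em Step 3: covering.} Fix $a\in\bbR$. Apply Lemma \ref{Lem: poly} to
the real and imaginary parts of the variables $\xi_i$ and of the
polynomials
\[
\tilde c_i,\qquad \tilde q_n-m_n\ \ (n\in J),\qquad \tilde\tau_1-a,\qquad
\tilde\tau_2-u .
\]
On $\{\Phi<4\}$ we have $|\xi|<2$ and $|c|\le3\varepsilon$. Moreover
$\|\delta b\|\le C'\sum|\delta\xi_i|$. Since $\sigma$ is bounded away
from zero, Theorem \ref{Th: contact} gives
\[
|d\tau_2|\le C'\Big(|d\tau_1|+|dc|+\sum_{n\in J}|dq_n|
+\varepsilon\sum_i|d\xi_i|\Big).
\]
By (\ref{eq: Taylor}) the same inequality holds for the Taylor
polynomials. Together with
$|du|\le|d(\tilde\tau_2-u)|+|d\tilde\tau_2|$, this gives
(\ref{eq: poly hyp}) with $K_0=C'$.

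Let $m_0$ be the number of real variables coming from $\beta$. Since
$(2L)^L/L!\le(2e)^L$, the B\'ezout number satisfies
\[
{\mathcal B}\le(2L)^{m_0+1}\Big(\frac{(2L)^L}{L!}\Big)^{4K_1}
\le C'N^C .
\]
If $a+iu$ lies within $\varepsilon/2$ of the conformal type of a torus in
$\cT$ with our pattern, then $u$ belongs to the projection of
$\{\Phi\le2\}$, by (\ref{eq: approx sol}). Now sum over the at most
$N^{C_1}$ patterns. We find that, for every $a$,
\begin{equation}\label{eq: slice}
{\rm meas}\,\big\{u:\ \dist(a+iu,\tau(\cT))<\varepsilon/2\big\}
\le C'N^C\varepsilon .
\end{equation}

The set $\tau(\cT)$ is bounded. Integrating over $a$, we see that its
$\varepsilon/2$-neighbourhood has area at most $C'N^C\varepsilon$. So
$\tau(\cT)$ is covered by $C'N^C/\varepsilon$ discs of radius
$\varepsilon$. As $\varepsilon=2^{-(\nu-5)L}$ and $L$ is an arbitrary
large integer, the upper box dimension of $\tau(\cT)$ is at most
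\[
1+\frac C{\nu-5}.
\]
The conformal types of our class form a countable union of such sets, and
$\nu$ is arbitrary. Hence they have Hausdorff dimension at most one. For
large $\nu$ the sets $\tau(\cT)$ have upper box dimension less than two,
so they are nowhere dense. Taking the union over all classes proves
part 1).

For part 2), repeat Steps 2 and 3 with $(\theta_1,\theta_2)$ or
$(\theta_2,\theta_1)$ in place of $(\tau_1,\tau_2)$, using the first
expression in (\ref{eq: contact}). Keep $a$ equal to the prescribed
rotation number. The analogue of (\ref{eq: slice}) shows that, in each
subclass, the values of the other rotation number form a set of upper box
dimension at most $C/(\nu-5)$. Letting $\nu\to\infty$ finishes the proof
of Theorem \ref{Th: main}. $\Box$

\end{document}
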